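\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{maincor}[thm]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\ \hfill $\Box$\par\bigskip}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Fr}{\op{Fr}}
\newcommand{\ad}{\op{ad}}

\begin{document}
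\begin{center}
{\LARGE\sf Uniform density and density on jets\\[4pt]
for monodromy actions on non-abelian cohomology}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the monodromy of an algebraic family of curves of genus at
least two, acting on the character variety of a semisimple group. For
every non-isotrivial family we show that the monodromy is Zariski dense
in the full symplectic pseudogroup: it has dense orbits on symplectic
frames of every order. If the family degenerates, as ample Lefschetz
pencils do, we deduce that every orbit outside a proper algebraic
subset is Zariski dense.
\end{abstract}

\tableofcontents

\section{Introduction}

All varieties are complex. Let $f:X\to B$ be a smooth projective family
of connected curves of genus $g\geq 2$ over a smooth connected
quasi-projective base. Choose $o\in B$ and put $\Gamma=\pi_1(B,o)$. For
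a connected reductive group $G$, the group $\Gamma$ acts on
\[
M_B(X_o,G)=\op{Hom}(\pi_1(X_o),G)/\!/G .
\]
The irreducible components of this space correspond to the topological
types of flat bundles (see \cite{Li}), so each is preserved. We fix one
and call it $M$.

Katzarkov, Pantev and Simpson \cite{KPS} considered
$G=\op{GL}(n,\C)$ with $n$ odd, and two kinds of families: those of
large genus whose monodromy contains a finite index subgroup of the
hyperelliptic mapping class group, and Lefschetz pencils of high degree
on a surface with $b_1=0$. They proved that invariant meromorphic
functions on $M$ are constant and that some orbit is Zariski dense.
They conjectured the same for all non-isotrivial families, and asked
whether all orbits in a Zariski open set are dense. Recently Banerjee
\cite{Ban} obtained a dense orbit for semisimple $G$ and sufficiently
ample pencils on any surface, together with ergodicity on the unitary
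character variety. He also observed that the conjecture needs a
correction when $G$ is not semisimple. Ergodicity was known earlier for
the whole mapping class group \cite{Gol97,PX} and for the Torelli group
\cite{FM,Bou}. See \cite{Fil25} for a discussion of monodromy groups
from the viewpoint of measure rigidity.

We strengthen the existence of one dense orbit in two directions. We
show that the derivatives of the monodromy, to all orders, are as large
as the symplectic form allows. Then we use this to confine all the
non-dense orbits to a single proper subvariety.

The first statement needs some notation. Suppose that
$G=G_1\times\dots\times G_m$ is a product of simple adjoint groups, so
that $M=M_1\times\dots\times M_m$. Let $M^\circ=\prod M_i^\circ$ be the
locus of irreducible representations with trivial centralizer. Each
$M_i^\circ$ is a smooth symplectic variety \cite{AB,Gol84}. Fix
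symplectic vector spaces $V_i$ with $\dim V_i=\dim M_i$ and put
$V=\bigoplus V_i$. A {\em $k$-frame} at $x\in M^\circ$ is a collection
of $k$-jets of local symplectomorphisms $(V_i,0)\to(M_i,x_i)$. These
frames form a principal bundle
\[
\Fr_k\to M^\circ
\]
under a connected algebraic group $\GG_k$, with
$\GG_1=\prod\op{Sp}(V_i)$. The action of $\Gamma$ lifts to $\Fr_k$. For
arbitrary semisimple $G$ we define $M^\circ$ and $\Fr_k$ by pulling back
from the adjoint group.

\begin{thm}\label{thmA}
Assume that $f$ is not isotrivial and that $G$ is semisimple.
\begin{description}
\item[{\em (i)}] For almost every unitary point $x\in M$, the orbit
$\Gamma x$ lies in no proper closed analytic subset of $M$. Invariant
meromorphic functions on $M^{\op{an}}$ are constant.
\item[{\em (ii)}] Let $x\in M^\circ$ be any point with Zariski dense
orbit. Then for every $k$, every $k$-frame at $x$ has a Zariski dense
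orbit in $\Fr_k$.
\item[{\em (iii)}] For every $k$, the Gauss--Manin connection on the
relative bundle of $k$-frames over the corresponding component of
$M_{DR}(X/B,G)$ has a Zariski dense leaf.
\end{description}
\end{thm}

Part (i) is the first step towards (ii), which is the main assertion.
For simple $G$, part (ii) says that the only algebraic differential
equations satisfied by all monodromy transformations are those
satisfied by all local symplectomorphisms. Applied to $G^r$, it gives
the same at $r$ general points simultaneously. Cantat and Loray
\cite{CL} proved a result of this kind for the two-dimensional
character varieties of the four-punctured sphere.

A {\em multitwist} is a product of non-zero powers of the Dehn twists
along a non-empty family of disjoint, pairwise non-isotopic, essential
simple closed curves. By stable reduction, the monodromy contains a
multitwist whenever $f$ degenerates, that is, whenever the image of $B$
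in ${\mathcal M}_g$ is not relatively compact. Write $x^{\rm ab}$ for
the image of $x\in M$ in the torus
$M^{\rm ab}=\op{Hom}(\pi_1(X_o),G/[G,G])$.

\begin{thm}\label{thmB}
Assume that the monodromy of $f$ contains a multitwist. If $G$ is
semisimple, there is a proper Zariski closed subset $Z\subset M$ such
that $\Gamma x$ is Zariski dense in $M$ for every $x\notin Z$. If $G$
is reductive, there is a proper Zariski closed $Z\subset M$ such that
for $x\notin Z$ the orbit $\Gamma x$ is Zariski dense if and only if
$\Gamma x^{\rm ab}$ is Zariski dense in $M^{\rm ab}$.
\end{thm}

No unitarity or transcendence condition is imposed on $x$. The theorem
answers the algebraic form of the question in \cite{KPS}. The analytic
form has a negative answer, as we explain in
Section~\ref{sec-further}. In the original setting we obtain:

\begin{maincor}\label{corC}
\begin{description}
\item[{\em (i)}] Suppose that the monodromy of $f$ contains a finite
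index subgroup of the hyperelliptic mapping class group, in any genus
$g\geq2$, or that $f$ is a Lefschetz pencil of high degree on a surface
with $b_1=0$. For every $n\geq1$ there is a proper Zariski closed subset
of $M_B(X_o,\op{GL}(n,\C))$ outside which $\rho$ has a Zariski dense
orbit if and only if $\det\rho$ has infinite order.
\item[{\em (ii)}] Let $f$ be non-isotrivial and let $G$ be reductive but
not semisimple. Then $M$ has a Zariski dense orbit if and only if all
invariant meromorphic functions are constant, if and only if no non-zero
class in $H_1(X_o,\Z)$ has finite $\Gamma$-orbit.
\end{description}
\end{maincor}

The proof in \cite{KPS} linearizes the action at one representation
with finite image. We work instead along the whole unitary locus, on
which each fiber of $f$ defines a K\"ahler metric.
Section~\ref{sec-prelim} studies how this metric varies, and proves
analogues of the theorem of the fixed part for invariant functions,
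lines and connections. The model for these is the work of Forni
\cite{For} and Filip \cite{Fil16} on the Kontsevich--Zorich cocycle.
The variation of Hodge structure that we use also appears in
\cite{FGLM}, in the study of two Veech groups.
Section~\ref{sec-proofs} deduces Theorem~\ref{thmA} by Cartan's theory
of prolongations, and then Theorem~\ref{thmB} by combining
Theorem~\ref{thmA} with Goldman's twist flows and two results on
unlikely intersections in tori. Section~\ref{sec-further} discusses
sharpness and the case which remains open.

\section{Preliminary results}\label{sec-prelim}

The map $M\to M^{\rm ad}\times M^{\rm ab}$, where $M^{\rm ad}$ is the
corresponding component for the adjoint group, is finite and
surjective. It therefore preserves and reflects Zariski density, both
algebraic and analytic, and so does the induced map on frames. We
assume from now on, unless stated otherwise, that $G$ is adjoint and
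non-trivial.

In this section and in Section~\ref{sec-A} we prove that certain
invariant objects do not exist, and for this we may shrink $\Gamma$. So
in these sections we replace $B$ by a smooth algebraic curve over which
$f$ is not isotrivial. Its universal cover has a non-constant
holomorphic map to Teichm\"uller space, which is a bounded domain.
Hence $B=\HH/\Gamma$ is hyperbolic of finite area. We write $b=s+it$
for the coordinate on $\HH$ and $d(b,b')$ for the distance of curvature
$-1$. Let $\mu_b\in H^1(X_b,T_{X_b})$ be the Kodaira--Spencer class. We
take the base point $o\in\HH$ so that $\mu_o\neq0$.

\subsection{The unitary locus}

Let $N=\prod N_i\subset M^\circ$ be the set of representations into a
maximal compact subgroup. It is a connected real analytic manifold with
$T_xN\otimes\C=T_xM$. Consequently a proper analytic subset of $M$ meets
$N$ in a null set. The symplectic form restricts to a real symplectic
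form $\omega$ on $N$, of finite volume \cite{Hue}. All integrals over $N$
are taken for this volume.

For $b\in\HH$, the theorem of Narasimhan--Seshadri and Ramanathan
\cite{Ram} identifies $N$ with the variety of stable $G$-bundles $E$ on
$X_b$, of the given topological type, with no non-trivial automorphism.
We obtain a complex structure $J=J_b$ on $N$, a K\"ahler metric
$h_b=\omega(\cdot,J_b\,\cdot)$, and its Levi-Civita connection
$\nabla^b$. They are products over the factors $N_i$, and are
$\Gamma$-equivariant in $(b,x)$. The subspace
\[
T^{0,1}_b=H^0(X_b,\ad E\otimes K)\subset H^1(X_b,\ad\rho)=T_xM
\]
is the Hodge filtration of a polarized variation of Hodge structure of
weight one on $\HH$. It is the kernel of the differential of the
holomorphic map which forgets the flat connection. So $J_b(x)$ is real
analytic in $(b,x)$.

The derivative of the Hodge filtration is the cup product with $\mu_b$.
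Following Hitchin \cite[\S2]{Hit90}, we express this as follows. For
$\mu\in H^1(X_b,T_{X_b})$ the function
\[
S_\mu(E,\phi)=\int_{X_b}\mu\,\langle\phi,\phi\rangle,\qquad
\phi\in H^0(X_b,\ad E\otimes K),
\]
is quadratic on the fibers of the holomorphic cotangent bundle. We
regard it also as a holomorphic section of $S^2T^{1,0}$. Then
$\partial_bJ$ kills $T^{1,0}$, and on $T^{0,1}$ it is a non-zero
constant multiple of
\begin{equation}\label{eq-KS}
T^{0,1}\xrightarrow{\ \omega\ }(T^{1,0})^*
\xrightarrow{\ S_{\mu_b}\ }T^{1,0}.
\end{equation}
In particular $\partial_tJ=J\,\partial_sJ$. Put $A_1=-\partial_tJ$ and
$A_2=\partial_sJ=JA_1$. These are $h_b$-symmetric elements of
$\fs:=\bigoplus\fsp(TN_i)$, and $\partial_sA_1+\partial_tA_2=0$. Hence
\begin{equation}\label{eq-var}
\begin{gathered}
\partial_sh=h(A_1\cdot,\cdot),\qquad\partial_th=h(A_2\cdot,\cdot),\\
(\partial_s^2+\partial_t^2)h=h(A_1\cdot,A_1\cdot)+h(A_2\cdot,A_2\cdot).
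\end{gathered}
\end{equation}
The same formulas hold on tensor powers, with $A_j$ acting as a
derivation. Since $b\mapsto J_b(x)$ is a holomorphic map to the Siegel
disc, the Cauchy estimates bound all $b$-derivatives of $h_b$, measured
by $h_b$, uniformly in $x$ and locally uniformly in $b$.

Let $\cC\to N$ be the affine bundle whose fiber at $x$ consists of the
values at $x$ of products of torsion-free symplectic connections on the
$N_i$. It is modeled on $\cE=\bigoplus S^3T^*N_i$. We view $c\in\cE$ as
a map $TN\to\fs$ through $\omega(c(u)v,w)=c(u,v,w)$. Each $\nabla^b$ is
a section of $\cC$.

\begin{lem}\label{lem-type}
The tensor $\partial_b\nabla^b\in\cE_\C$ has type $(1,2)$. If its
component on $N_i$ vanishes identically, then $S_{\mu_b}$ is
$\nabla^b$-parallel on $N_i$.
\end{lem}
\pf Put $c=\partial_b\nabla^b$. Differentiating $\nabla^bJ_b=0$ gives
\[
[c(u),J]=-\nabla^b_u(\partial_bJ).
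\]
With \eqref{eq-KS} this proves the second assertion. The right side
kills $T^{1,0}$, so $c(u,v,w)=0$ for $v,w\in T^{1,0}$. Thus
$c^{3,0}=c^{2,1}=0$. The right side vanishes for $u\in T^{0,1}$ because
$S_{\mu_b}$ is holomorphic. Thus $c^{0,3}=0$. \eop

\begin{lem}\label{lem-growth}
We have $h_b\leq e^{d(b,b')}h_{b'}$ on $N$. For each $x\in N$ there is a
constant $C(x)$ with $|\nabla^b-\nabla^o|_{h_b}(x)\leq
C(x)e^{5d(b,o)}$ for all $b$.
\end{lem}
\pf By Royden's theorem \cite{Roy}, the marked surfaces $X_b$ and
$X_{b'}$ are related by a quasiconformal map of dilatation at most
$Q=e^{d(b,b')}$. It distorts $L^2$ norms of one-forms by at most
$Q^{1/2}$. If a tangent vector at the flat connection $D$ is represented
by a $D$-closed form $a$, its $h_b$-norm is
$\min_\xi\|a+D\xi\|_b$, the minimum being over $W^{1,2}$ sections of the
adjoint bundle. The first assertion follows.

Now take $b'=o$. Let $D$ and $a$ vary smoothly in one real parameter,
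independently of $b$, and let $\xi$ be the minimizer at the initial
parameter. The derivative of the squared norm is
\[
2\langle a+D\xi,\ \dot a+[\dot D,\xi]\rangle_b .
\]
Both $\|a+D\xi\|_b$ and $\|D\xi\|_b$ are at most $\|a\|_b=O(Q^{1/2})$.
The adjoint bundle has no flat sections, so the Poincar\'e inequality on
$X_o$ gives $\|\xi\|_{L^2(X_o)}=O(\|D\xi\|_o)=O(Q)$. The derivative is
therefore $O(Q^2)$. In fixed coordinates the first derivatives of $h_b$
at $x$ are thus $O(Q^2)$, and the Christoffel symbols are $O(Q^3)$.
Measuring with $h_b$ costs a further factor $O(Q^{3/2})$. \eop

\subsection{Quadratic Hitchin Hamiltonians}

In this subsection $G$ is simple and the curve $C=X_o$ is fixed. We
regard $N$ as a K\"ahler algebraic variety, and $T$ and $T^*N$ denote its
holomorphic tangent and cotangent bundles. The tensor $S_\mu$ may be
degenerate at every point of $N$. The following properties will take the
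place of non-degeneracy.

\begin{prop}\label{prop-hitchin}
Let $0\neq\mu\in H^1(C,T_C)$.
\begin{description}
\item[{\em (a)}] The vector fields in the image of $S_\mu:\Omega^1\to
T$, with their iterated brackets, span $T$ on a dense Zariski open set.
\item[{\em (b)}] No connected finite cover of $N$ carries a non-trivial
parallel orthogonal splitting $T=T'\oplus T''$ into complex subbundles
with $S_\mu\in S^2T'\oplus S^2T''$.
\item[{\em (c)}] The tensor $S_\mu$ is not parallel.
\end{description}
\end{prop}

We recall what we need about the Hitchin map $\op{Hit}:T^*N\to\mathcal
A$ from \cite{Hit87} and \cite[Theorems II.6 and III.2]{Fal}. It is
dominant, and $S_\mu$ is the pullback of a non-zero linear function on
the vector space $\mathcal A$. It extends to a proper map on the
quasi-projective moduli space of Higgs bundles. The components of a
general fiber of this extension are Lagrangian abelian varieties. Unless
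$(g,G)=(2,\op{PGL}_2)$, the complement of $N$ in its component of the
stack $\op{Bun}_G$ has codimension at least two, and so does the
complement of $T^*N$ in the Higgs moduli space. The same then holds for
the complement of $N$ in the normal projective moduli space of
semistable bundles.

\begin{lem}\label{lem-cover}
Suppose $(g,G)\neq(2,\op{PGL}_2)$. The universal cover $N'\to N$ is
finite, $\op{Pic}N'$ embeds in $\Z$, holomorphic tensors on $N'$ are
algebraic, and $H^0(N',\Omega^p)=0$ for $p>0$.
\end{lem}
\pf A component of $\op{Bun}_G$ has the homotopy type of the classifying
space of the gauge group $\mathcal G$ \cite{AB}. By the codimension
estimate, $\pi_1N=\pi_0\mathcal G$ and $\pi_2N=\pi_1\mathcal G$. As
$\pi_1G$ is finite, $\pi_2G=0$ and $\pi_3G=\Z$, the cell decomposition
of $C$ shows that the first group is finite and the second has rank at
most one. So $H^2(N',\Z)=\op{Hom}(\pi_2N,\Z)$ embeds in $\Z$. The Picard
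group of a smooth simply connected variety embeds in $H^2$. Holomorphic
tensors are algebraic by Hartogs' theorem and GAGA, since $N'$ has a
normal projective compactification with boundary of codimension at least
two.

Given a non-zero $p$-form on $N'$, the symmetric product of its Galois
conjugates is a non-zero section $\eta$ of some
$(\Omega_N^1)^{\otimes e}$, $e>0$. Every $G$-bundle is trivial away from
a point \cite{DS}, so some Schubert variety of the affine Grassmannian
dominates $N$. Resolving it, we get a smooth projective rational variety
$Y$ and a morphism $Y\to\op{Bun}_G$ dominating $N$. The pullback of
$\eta$ to a smooth atlas of $\op{Bun}_G$ extends across codimension two,
and $Y\to\op{Bun}_G$ lifts locally to the atlas. So $\eta$ gives a
non-zero regular section of $(\Omega^1_Y)^{\otimes e}$. A rational
variety has no such section. \eop

The next argument combines Bott's partial connection \cite{Bott} with
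the restriction to abelian fibers used in \cite[\S5]{Hit90}.

\begin{lem}\label{lem-bott}
Suppose $(g,G)\neq(2,\op{PGL}_2)$ and let $0\neq S\in H^0(N',S^2T)$. The
smallest saturated subsheaf $\mathcal F\subset T$ which contains the
image of $S$ and is closed under brackets is $T$.
\end{lem}
\pf Suppose that $\mathcal F$ has corank $p>0$. Let $L\subset\Omega^p$
be the saturated invertible subsheaf defining it, and let
$\pi:T^*N'\to N'$ be the projection. The Hamiltonian vector field $\xi$
of $S$ is tangent to the foliation $\pi^{-1}\mathcal F$. So for a local
generator $\eta$ of $L$, the Lie derivative of $\pi^*\eta$ along $\xi$
is a multiple of $\pi^*\eta$. The coefficient is regular, because
$\pi^*\eta$ vanishes only in codimension two or more. Thus $\xi$ lifts
to the line bundle $\pi^*L$.

Let $P^\circ$ be a component of a general fiber of $T^*N'\to\mathcal A$.
By purity of the branch locus, it is the complement of a set of
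codimension at least two in an abelian variety $P$. The function $S$ is
therefore constant on $P^\circ$. Since $P^\circ$ is Lagrangian, $\xi$ is
tangent to it, and extends to a constant vector field on $P$. This field
is non-zero for a general fiber. The bundle $\pi^*L|_{P^\circ}$ extends
to a line bundle $\bar L$ on $P$, and the lift of $\xi$ extends too. So
$\bar L$ is invariant under a one-parameter group of translations. Hence
no power of $\bar L$, positive or negative, is ample.

On the other hand, an ample bundle on the Higgs moduli space gives an
element of $\op{Pic}(T^*N')=\op{Pic}N'\subset\Z$ which is ample on $P$.
It follows that $L$ is trivial. This gives a non-zero $p$-form on $N'$,
contrary to Lemma~\ref{lem-cover}. \eop

\noindent{\bf Proof of Proposition~\ref{prop-hitchin}.}
Suppose first that $(g,G)\neq(2,\op{PGL}_2)$. Lemma~\ref{lem-bott} gives
(a). In (b), the subbundles $T'$ and $T''$ are holomorphic and
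integrable. One of the two components of $S_\mu$ is non-zero, and it
contradicts Lemma~\ref{lem-bott}. If $S_\mu$ were parallel, its image
would be integrable, hence equal to $T$. Its determinant would
trivialize $K_{N'}^{-2}$. By Lemma~\ref{lem-cover}, $K_{N'}$ would be
trivial and yet have no section. This proves (c).

Now let $g=2$ and $G=\op{PGL}_2$, so that $\dim N=3$. For (a) we may
assume that $S_\mu$ is everywhere degenerate. Take a very general $E$, so
that $\ad E$ is stable, and $0\neq\phi\in\ker S_\mu$. Then
$\mu\phi=\bar\partial\xi$ for a smooth section $\xi$ of $\ad E$. The
function $S_\mu$ vanishes on the total space of its kernel bundle, and is
critical there in the fiber directions. So $dS_\mu=0$ at $(E,\phi)$.
For a variation $(a,\dot\phi)$, where $a$ is an arbitrary $(0,1)$-form
and $\bar\partial\dot\phi+[a,\phi]=0$, we have
$dS_\mu=\pm2\int\langle\xi,[a,\phi]\rangle$. Hence $[\xi,\phi]=0$.

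Thus $\xi$ is a section of the line subbundle $T_C(D)\subset\ad E$
spanned by $\phi$, where $D$ is the divisor of zeros of $\phi$. So $\mu$
dies in $H^1(T_C(D))$, and $D\neq0$. By stability $D$ is a single point
$y$. Then $\mu$ is evaluation of quadratic differentials at $y$, which
leaves at most two choices for $y$. For one of them, the vector space
$\ker S_\mu$ must equal $H^0(\ad E\otimes K(-y))$. The image of $S_\mu$
is therefore the image of $z^{-1}\fg[[z]]$ in $H^1(\ad E)$, where $z$ is
a coordinate at $y$. Now $z^{-1}\fg[[z]]$ generates the Lie algebra
$\fg((z))$, which acts transitively on the space of bundles formally
trivialized at $y$. This proves (a).

For (b) and (c), let $N'$ be a connected finite cover of $N$. We make
the following claim. {\em Let $H$ be a non-constant holomorphic function
on $T^*N'$, locally constant on the general Hitchin fiber. Then a
continuous function invariant under the flow of $H$ is locally constant
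on almost every Hitchin fiber.}

Write $C$ as $y^2=p(z)$ with $\deg p=6$, so that $\mathcal A$ is the
space of polynomials $q(z)$ of degree at most two. The general compact
fiber $P_q$ is connected and isogenous to the Jacobian of
$w^2=p(z)q(z)$. Moving one root of $q$ already gives a Zariski dense
monodromy group in $\op{Sp}_6$ \cite[Theorem 10.1.16]{KS}. The function
$H$ comes from a finitely valued function of $q$, and each branch
defines a constant vector field on $P_q$. Consider the classes in
$H^1(P_q,{\mathbb Q})$ which annihilate the complex line of this field
for all $q$ in an open set. By analytic continuation they form a proper
subspace stable under a finite index subgroup of the monodromy, so they
are zero. By Kronecker's theorem, the complex flow lines are dense in
$P_q$ for almost every $q$. A flow line meeting $T^*N$ leaves it only at
a discrete set of complex times, which does not disconnect the line. So
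on a component of the fiber in $T^*N'$, the finite set of values of our
function on the sheets over $T^*N$ is constant. The claim follows.

Suppose that $S_\mu=S'+S''$ as in (b). By (a) both terms are non-zero.
Locally $N'$ is a K\"ahler product, and $S'$, $S''$ are holomorphic
tensors tangent to its two factors. We show that each depends only on
its own factor. Let $\ell$ be a generic Hitchin direction, that is, any
class in $H^1(C,T_C)$, and let $\sigma$ be the automorphism
$(\phi',\phi'')\mapsto(\phi',-\phi'')$ of $T^*N'$; neither is needed if
\begin{equation}\label{eq-split}
\nabla_uS''=0\ \text{ for }u\in T',\qquad
\nabla_uS'=0\ \text{ for }u\in T''.
\end{equation}
In this exceptional case we include \eqref{eq-split} among the
hypotheses of (b). It will be verified where (b) is used, in
Proposition~\ref{prop-lie}. Under \eqref{eq-split}, $S'$ and $S''$
Poisson commute with $S_\mu$, and by the claim they are locally constant
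on the general fiber. The flow of $S'$ preserves $|\phi''|^2$, and that
of $S''$ preserves $|\phi'|^2$. By the claim again, $|\phi|^2$ is
constant on almost every fiber. The same conclusion holds if $S_\mu$ is
parallel, for then its flow preserves $|\phi|^2$.

A general $E\in N$ has no non-zero nilpotent Higgs field \cite{Lau}. So
$\op{Hit}:T_E^*N\to\mathcal A$ is surjective and satisfies
$|\phi|^2\leq c\,|\op{Hit}(\phi)|$. This inequality now spreads to almost
every fiber, and by continuity to all of $T^*N$. Hence no bundle in $N$
has a non-zero nilpotent Higgs field. But the stable bundles which have
one form a divisor \cite{PP}, whereas those with a non-trivial
automorphism form a curve. This contradiction proves (c), and proves (b)
in the form stated above, with \eqref{eq-split} assumed when
$(g,G)=(2,\op{PGL}_2)$. \eop

\subsection{Theorems of the fixed part}

We return to an arbitrary adjoint $G$ and to the real tangent bundle.
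The first result treats invariant functions. The superharmonicity in its
proof is an infinite-dimensional analogue of that of the reciprocal of
extremal length, cf.\ \cite{Miy}.

\begin{prop}\label{prop-ergodic}
The action of $\Gamma$ on $N$ is ergodic.
\end{prop}
\pf Let $F\in L^2(N)$ be real and invariant. Write $X_u$ for the
Hamiltonian vector field of $u$, and put
\[
q_b(u,v)=\int_N\bigl(uv+h_b(X_u,X_v)\bigr).
\]
By Lemma~\ref{lem-growth}, the completion $\mathcal H$ of
$C_c^\infty(N)$ for $q_b$ is independent of $b$. The forms $q_b$ on
$\mathcal H$ depend smoothly on $b$ in operator norm. Define
$u=u(b)\in\mathcal H$ by $q_b(u,v)=\int Fv$ for all $v\in\mathcal H$. The
function $R(b)=\int Fu$ is smooth, descends to $B$, and satisfies
$0\leq R\leq\|F\|^2$.

Denote derivatives in $s$ and $t$ by subscripts. We have
$q(u_s,v)=-q_s(u,v)$. Hence $R_s=-q_s(u,u)$ and
$R_{ss}=-q_{ss}(u,u)+2q(u_s,u_s)$, and likewise for $t$. Put
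\[
Y=A_1X_u,\qquad Z=JX_{u_t}-X_{u_s},\qquad e=\|u_s\|^2+\|u_t\|^2,
\]
all norms being $L^2$ norms. The integral of the Poisson bracket of two
elements of $\mathcal H$ is zero, so $X_{u_s}$ is orthogonal to
$JX_{u_t}$. Using \eqref{eq-var} we obtain two expressions for the same
quantity:
\[
q(u_s,u_s)+q(u_t,u_t)=e+\|Z\|^2=\langle Y,Z\rangle .
\]
Also $(q_{ss}+q_{tt})(u,u)=2\|Y\|^2$. Therefore
\[
\tfrac12(R_{ss}+R_{tt})=-\|Y\|^2+2\langle Y,Z\rangle-\|Z\|^2-e
=-\|Y-Z\|^2-e .
\]
A bounded superharmonic function on an algebraic curve is constant. So
$e=0$, whence $Z=0$ and $Y=0$.

Take $b=o$. By \eqref{eq-KS}, the equation $Y=0$ says that $u$ is killed
by the holomorphic vector fields in the image of $S_{\mu_o}$. As a
distribution it is then killed by their brackets. By
Proposition~\ref{prop-hitchin}(a), $\partial u=0$ on a dense Zariski open
set. Since $u$ is real, it is constant. The equation defining $u$ now
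gives $F=u$. \eop

\begin{lem}\label{lem-line}
Let $\ell$ be an invariant measurable line field in the vector bundle on
$N$ associated with $\Fr_1$ and a rational representation of $\GG_1$. For
almost every $x$, the line $\ell_x$ is preserved by $\partial_sJ_b$ and
$\partial_tJ_b$ for all $b$.
\end{lem}
\pf Embed the representation in a sum of tensor powers of $V$, and choose
$0\neq v\in\ell_x$. By \eqref{eq-var},
\[
(\partial_s^2+\partial_t^2)\log|v|_b^2=
\sum_{j=1,2}\frac{|A_jv|^2|v|^2-\langle A_jv,v\rangle^2}{|v|^4}\geq0,
\]
with equality exactly when $A_1$ and $A_2$ preserve $\ell_x$. The form
$\eta=\int_Nd\log|v|_b^2$ on $\HH$ does not depend on the choice of $v$
and descends to $B$. It is bounded for the hyperbolic metric by
Lemma~\ref{lem-growth}. The cusps are surrounded by arbitrarily short
loops, so Stokes' theorem gives $\int_Bd{*\eta}=0$. Hence equality holds
almost everywhere. \eop

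For connections we lack a bound uniform in $x$. The next lemma makes such
a bound unnecessary.

\begin{lem}\label{lem-liouville}
Let $u:\HH\times N\to[0,\infty)$ be measurable and $\Gamma$-invariant.
Suppose that for almost every $x$ the function $u(\cdot,x)$ is smooth,
has subharmonic logarithm or is zero, and satisfies
$\log(1+u)\leq C(x)(1+d(b,o))$. Then $u(\cdot,x)$ is constant for almost
every $x$.
\end{lem}
\pf Put $w=\log(1+u)$, a function on the finite measure space
$\Omega=(\HH\times N)/\Gamma$. Let $\Delta$ be the hyperbolic Laplacian
in $b$, and let $m_r$ be the average over circles of radius $r$ in $\HH$.
The geodesic flow $g_r$ on $(T^1\HH\times N)/\Gamma$ preserves a finite
measure. So $m_r$ preserves integrals over $\Omega$, and
$(w\circ g_r)/r\to0$ in measure. For $r\geq1$ the last function is bounded
by a finite measurable function on $\Omega$. Bounded convergence on its
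sublevel sets shows that $m_rw/r\to0$ in measure.

The function $w$ is subharmonic in $b$. Put $\varphi=\min(1,\Delta w)$
and
\[
\varphi_r=\frac1r\int_0^r\frac{1}{\sinh\sigma}
\int_0^\sigma(m_\tau\varphi)\sinh\tau\,d\tau\,d\sigma .
\]
Green's formula gives $0\leq\varphi_r\leq\min(1,m_rw/r)$, so
$\int_\Omega\varphi_r\to0$. But by its definition
$\int_\Omega\varphi_r\to\int_\Omega\varphi$. Hence $\Delta w=0$ almost
everywhere. Where $u>0$ we have $\Delta w\geq|du|^2/(u(1+u)^2)$, and the
lemma follows. \eop

\begin{prop}\label{prop-connection}
Let $\cE'\subset\cE$ be an invariant measurable subbundle, stable under
the action of every $J_b\in\fs$. If $\cC/\cE'$ has an invariant
measurable section, then at almost every point $\nabla^b-\nabla^o\in\cE'$
for all $b$.
\end{prop}
\pf For almost every $x$, the quotient $\cE_x/\cE'_x$ is a polarized real
variation of Hodge structure of weight three on $\HH$. Write its flat
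connection as $(D'+\theta)+(D''+\theta^*)$, with $\theta$ the Higgs
field. If $e$ is a section of one Hodge bundle with $D''e=0$ and
$\theta e=0$, Griffiths' curvature formula \cite[\S7]{Sch} gives
\[
\partial_b\partial_{\bar b}|e|^2=|D'e|^2+|\theta^*e|^2 ,
\]
and $\log|e|^2$ is subharmonic. Suppose in addition that $e$ is
measurable and equivariant in $(b,x)$, and grows at most exponentially in
$d(b,o)$. Then $|e|$ is constant in $b$ by Lemma~\ref{lem-liouville}, and
so $e$ is flat.

Let $\nabla$ be the invariant section and put $\nu=\nabla^b-\nabla$. This
is a real equivariant section of $\cE/\cE'$, of at most exponential
growth by Lemma~\ref{lem-growth}. By Lemma~\ref{lem-type},
$\partial_b\nu$ has type $(1,2)$ and $\partial_{\bar b}\nu$ has type
$(2,1)$. Thus $D''\nu^{0,3}=0$, and $\theta\nu^{0,3}=0$ for reasons of
type. So $\nu^{0,3}$ is flat. The section $\nu-\nu^{0,3}$ has the same
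derivatives as $\nu$. Comparing types gives $D''\nu^{1,2}=0$ and
$\theta\nu^{1,2}=0$, so $\nu^{1,2}$ is flat. The other two components are
the conjugates of these. Hence $\nu$ is independent of $b$. \eop

\section{Proofs of the main theorems}\label{sec-proofs}

\subsection{The case of a non-isotrivial family}\label{sec-A}

Let $\fa_x\subset\fs_x$ be the Lie algebra generated by all the $J_b(x)$,
$b\in\HH$.

\begin{prop}\label{prop-lie}
For almost every $x$ we have $\fa_x=\fs_x$.
\end{prop}
\pf By analyticity, $\fa$ is an analytic subbundle on the open set $U$
where its rank is maximal, and $U$ is invariant and has full measure. Let
$\fn$ be the normalizer of $\fa$ in $\fs$, and let
\[
\fn^{(1)}=\{c\in\cE:\ c(u)\in\fn\text{ for all }u\in TN\}
\]
be its first prolongation. It is stable under $\fn$, which contains every
$J_b$.

{\em Step 1: $\fa$ is parallel.} For $x\in U$ and $\nabla\in\cC_x$
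consider the second fundamental form
\[
\op{II}(\nabla)\in T_x^*N\otimes\op{Hom}(\fa_x,\fs_x/\fa_x).
\]
We have $\op{II}(\nabla+c)=\op{II}(\nabla)+\delta c$, where $\delta$ is
$\fn$-equivariant with kernel $\fn^{(1)}$. The form $\omega$ induces a
bilinear form on every tensor space. Since $h_o$ is positive, this form
is non-degenerate on each real subspace stable under $J_o$. So it induces
a non-degenerate form on the target of $\op{II}$, which is non-degenerate
on $\delta\cE$. The condition $\op{II}(\nabla)\perp\delta\cE$ therefore
defines a section of $\cC/\fn^{(1)}$. It is invariant, since it is
constructed from $\fa$ and $\omega$ alone.
Proposition~\ref{prop-connection} gives
\begin{equation}\label{eq-diff}
\nabla^b-\nabla^o\in\fn^{(1)} .
\end{equation}
Hence $\nabla^o_uJ_b=[(\nabla^o-\nabla^b)(u),J_b]\in\fa$, and $\fa$ is
$\nabla^o$-parallel on $U$.

The connection $\nabla^o$ is analytic. So on any ball in $N$, the germ of
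$\fa$ at a point of $U$ extends to a parallel bundle of Lie algebras. The
extension contains every $J_b$ by analytic continuation, so it agrees
with $\fa$ at all points of $U$ in the ball. These extensions glue. We
now let $\fa$ denote the resulting parallel bundle on $N$. Then $\fn$ and
$\fn^{(1)}$ are parallel, and \eqref{eq-diff} holds everywhere by
continuity.

{\em Step 2: the structure of $\fn^{(1)}$.} The $h_o$-adjoint of
$\xi\in\fs$ is $-J_o\xi J_o^{-1}$, so $\fn$ is closed under adjoints. We
can therefore write $T_xM=\bigoplus W_\alpha$, where each $W_\alpha$ is an
irreducible $\fn_\C$-module contained in one $T_{x_i}M_i$. Let
$c\in\fn_\C^{(1)}$. For $u\in W_\alpha$, $v\in W_\beta$ and
$\alpha\neq\beta$ we have
\[
c(u)v=c(v)u\in W_\alpha\cap W_\beta=0 .
\]
Call $\alpha$ {\em active} if $c(u)v\neq0$ for some $c$ and some
$u,v\in W_\alpha$. By the symmetry of $c$, such a vector $c(u)v$ is
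$\omega$-orthogonal to all other $W_\beta$. By irreducibility, so is all
of $W_\alpha$. Thus an active $W_\alpha$ is symplectic.

We use Cartan's classification, as completed by Kobayashi and Nagano
\cite{KN}: an irreducible complex linear Lie algebra with non-zero first
prolongation is $\mathfrak{sl}(W)$ or $\fsp(W)$, or contains the scalars.
So for active $\alpha$ the image of $\fn_\C$ in $\fsp(W_\alpha)$ is
everything. The elements of $\fn_\C$ which kill all other $W_\beta$ form
an ideal of $\fsp(W_\alpha)$ containing $c(u)$. Hence
$\fsp(W_\alpha)\subset\fn_\C$. Since $J_o\in\fa$ does not commute with
this simple algebra, and $\fa$ is an ideal of $\fn$, we get
\[
\fsp(W_\alpha)\subset\fa_\C,\qquad
\fn^{(1)}_\C=\bigoplus_{\alpha\ \rm active}S^3W_\alpha^* .
\]
The active subspaces are thus determined by $\fn$ up to order. They are
real: the conjugate of $W_\alpha$ is active, and it is not orthogonal to
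$W_\alpha$ because $\omega(v,J_o\bar v)>0$ for $v\neq0$.

{\em Step 3: conclusion.} Restrict to a slice $N_i\times\{\rm point\}$.
On a finite cover of $N_i$, the active subspaces in $TN_i$ and the
orthogonal complement of their sum give a parallel orthogonal splitting
of $TN_i$. Each summand is preserved by $\fa$, hence by $J_o$ and
$\partial_bJ$. By \eqref{eq-KS}, $S_{\mu_o}$ is block diagonal. By
\eqref{eq-diff}, $c=\partial_b\nabla^b$ lies in $\fn_\C^{(1)}$. So for
$u$ in any one summand, $\nabla^o_u(\partial_bJ)=-[c(u),J_o]$ at $b=o$ is
supported in that summand. This is condition \eqref{eq-split} for every
grouping of the summands into two blocks. By
Proposition~\ref{prop-hitchin}(b) there is only one non-zero summand. If
it were not active, $c$ would vanish on $N_i$, contrary to
Lemma~\ref{lem-type} and Proposition~\ref{prop-hitchin}(c). So
$\fsp(TN_i)\subset\fa$ for every $i$. \eop

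The next theorem says that the algebraic hull of the action on $k$-frames,
in the sense of Zimmer \cite{Zim}, is all of $\GG_k$.

\begin{theo}\label{theo-hull}
Let $H\subset\GG_k$ be an algebraic subgroup. If $\Fr_k/H$ has an
invariant measurable section over $N$, then $H=\GG_k$.
\end{theo}
\pf Let $k=1$. By Chevalley's theorem $H$ is the stabilizer of a line in a
representation, and the section gives an invariant line field. By
Lemma~\ref{lem-line} it is preserved by the Lie algebra $\fa'$ generated
by all $\partial_sJ_b$ and $\partial_tJ_b$. This algebra contains every
$J_b-J_o$. Since $[J,\partial_sJ]=2\partial_tJ$ and
$[J,\partial_tJ]=-2\partial_sJ$, it is normalized by $J_o$. So $\fa'$ is
an ideal of codimension at most one in $\fa=\fs$. As $\fs$ is semisimple,
$\fa'=\fs$ and $H=\GG_1$.

Let $k=2$. We have $\GG_2=\GG_1\ltimes\bigoplus S^3V_i^*$, and the
restriction of $\Fr_2/\GG_1$ to $N$ is the complexification of $\cC$. By
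the case $k=1$, $H$ maps onto $\GG_1$. The modules $S^3V_i^*$ are
irreducible and pairwise non-isomorphic, and Levi subgroups are
conjugate. So $H$ is conjugate to
$\GG_1\ltimes\bigoplus_{i\in I}S^3V_i^*$ for some set $I$. Taking real
parts, we get an invariant section of $\cC/\cE'$ with
$\cE'=\bigoplus_{i\in I}S^3T^*N_i$. For $i\notin I$,
Proposition~\ref{prop-connection} and Lemma~\ref{lem-type} would make
$S_{\mu_o}$ parallel on $N_i$, contrary to
Proposition~\ref{prop-hitchin}(c). Hence $H=\GG_2$.

For $k>2$, the unipotent radical of $\GG_k$ has Lie algebra
$\bigoplus_i\bigoplus_{j=3}^{k+1}S^jV_i^*$, with the truncated Poisson
bracket. It is generated by its cubic part, since $\{S^3,S^j\}$ is a
non-zero submodule of the irreducible module $S^{j+1}$. As $H$ maps onto
$\GG_2$, it equals $\GG_k$. \eop

\noindent{\bf Proof of Theorem~\ref{thmA}.}
By Proposition~\ref{prop-ergodic} almost every orbit in $N$ is dense in
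$N$. No proper analytic subset contains $N$, and a meromorphic function
constant on an open subset of $N$ is constant. This proves (i).

Let $Y\subset\Fr_k$ be a closed invariant set whose fibers $Y_x$ are
Zariski closed. We claim that for almost every $x\in N$ the fiber $Y_x$
is empty or full. Let $R\subset\C[\GG_k]$ be a finite-dimensional
submodule. It defines a space $R_x$ of regular functions on the fiber of
$\Fr_k$ at $x$. Those vanishing on $Y_x$ give an invariant measurable
section of the associated Grassmann bundle. The action on $N$ is ergodic,
and $\GG_k$-orbits in a Grassmannian are locally closed. So the section
takes values in a single orbit $\GG_k/H$ almost everywhere
\cite[5.2.11]{Zim}. By Theorem~\ref{theo-hull}, $H=\GG_k$. Exhausting
$\C[\GG_k]$ by such $R$, we see that the ideal of $Y_x$ is invariant under
all translations. This proves the claim.

In (ii), let $Y$ be the Zariski closure of the orbit of the frame. Its
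image in $M^\circ$ is constructible and dense, so it contains almost all
of $N$. By the claim $Y$ contains the fibers over almost all of $N$.
Hence $Y=\Fr_k$.

In (iii), take the leaf through a frame at a point as in (i). Its Zariski
closure is a union of leaves, so the part $Y$ lying over $o$ is
invariant. The algebraic structure on a fiber of $\Fr_k\to M^\circ$ is the
same on the Betti and de Rham sides. The image of $Y$ is constructible in
the de Rham space, and dense by (i). As before $Y$ is everything, and so
is the closure of the leaf. \eop

\subsection{The case of a monodromy with a multitwist}

We return to the original base $B$. Suppose that the monodromy contains a
multitwist $\tau=\prod_{j=1}^lT_{c_j}^{n_j}$. Then it is infinite, so $f$
is not isotrivial and Theorem~\ref{thmA} applies. Let $d=\dim M$, and let
$\TT$ be the product of $l$ copies of a maximal torus of $G$. The
following is Goldman's description of $\tau$ by twist flows
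\cite{Gol86,Gol97}.

\begin{lem}\label{lem-twist}
There are a dense Zariski open set $U\subset M^\circ$, a connected finite
\'etale cover $\tilde U\to U$, and a smooth morphism
$\lambda:\tilde U\to\TT$ with the following property. For
$\tilde x\in\tilde U$ over $x$ there is a morphism $\beta:\TT\to M$,
immersive at $1$, with
\[
\tau^p(x)=\beta(\lambda(\tilde x)^p)\quad\text{for all }p\in\Z .
\]
The image $\cD_x$ of $d\beta_1$ is the symplectic orthogonal of
$\ker d\lambda$, and meets each $T_{x_i}M_i$ non-trivially.
\end{lem}
\pf Let $U$ be the set of $\rho$ such that the centralizer of each
$\rho(c_j)$ is a maximal torus, and $H^0(\Sigma,\ad\rho)=0$ for each
component $\Sigma$ of $X_o\setminus\bigcup c_j$. Let $\tilde U$ be a
component of the cover parametrizing choices of Borel subgroups
containing the $\rho(c_j)$. Such a choice identifies the product of the
centralizers with $\TT$. Put $\lambda=(\rho(c_j)^{n_j})_j$, and let
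$\beta$ reglue the local system along the $c_j$ by elements of the
centralizers. With suitable orientations this gives the formula for
$\tau^p$. The differential $d\beta_1$ is the Mayer--Vietoris map
$\bigoplus H^0(c_j,\ad\rho)\to H^1(X_o,\ad\rho)$, which is injective by
the condition on the $\Sigma$. Its dual is the restriction to
$\bigoplus H^1(c_j,\ad\rho)$, which is $d\lambda$ up to the factors
$n_j$. All this is compatible with the product decomposition of $G$.

It remains to see that $U$ is not empty. We may enlarge $\{c_j\}$ to a
pants decomposition. Cut $X_o$ along some of these curves into one-holed
tori and pairs of pants bounded by three distinct curves. A general
representation of such a piece $\Sigma$ into the simply connected cover
of $G$ satisfies the required conditions. On a one-holed torus this uses
that two general Cartan subalgebras meet in zero. The map to the boundary
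conjugacy classes is dominant, because
$H^2(\Sigma,\partial\Sigma;\ad\rho)=H^0(\Sigma,\ad\rho)^*=0$. So general
conjugacy classes on the cutting curves are realized by such
representations on all pieces. This stays true if the class on one side
of one curve is multiplied by a prescribed central element. Gluing gives
a representation into $G$, of any prescribed topological type, which
satisfies the conditions. These conditions are Zariski open. \eop

We use Theorem~\ref{thmA} to put translates of $\lambda$ in general
position. Put $r=2d$.

\begin{lem}\label{lem-position}
There are $\gamma_1,\dots,\gamma_r\in\Gamma$, a dense Zariski open set
$U'\subset\bigcap\gamma_j^{-1}U$, a connected finite \'etale cover
$W\to U'$, and lifts $\tilde\gamma_j:W\to\tilde U$ of the $\gamma_j$,
such that:
\begin{description}
\item[{\em (a)}] at every point of $U'$, any $d$ of the subspaces
$\gamma_j^*\cD$ span the tangent space;
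\item[{\em (b)}] the map
$\Lambda=(\lambda\circ\tilde\gamma_j)_j:W\to\TT^r$ is an immersion, and no
non-trivial character of $\TT^r$ is constant on its image.
\end{description}
\end{lem}
\pf Let $\mathcal P$ be the pullback of $\Fr_1$ to $\tilde U$. It is
irreducible, and each $e\in\mathcal P$ gives a surjection
$\psi(e)=d\lambda\circ e:V\to\op{Lie}\TT$. Consider two open conditions
on a square array $(e_{jk})\in\mathcal P^{r\times r}$:
\begin{itemize}
\item any $d$ of the kernels of the $\psi(e_{j1})$ have zero
intersection;
\item the block matrix $(\psi(e_{jk})):V^r\to(\op{Lie}\TT)^r$ is
surjective.
\end{itemize}
The first can be satisfied because $\cD$ meets each $TM_i$, and
$\op{Sp}(V_i)$ is transitive on non-zero vectors. The second is satisfied
by $e_{jk}=\pm e$ with an invertible matrix of signs. So for a general
array in $\Fr_1^{r\times r}$, both hold for all of its lifts.

By Theorem~\ref{thmA} for $G^r$, there are frames $e_1,\dots,e_r$, at
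points $y_1,\dots,y_r$, whose joint orbit is dense in $\Fr_1^r$. We can
therefore choose the $\gamma_j$ so that the array $(\gamma_je_k)$ is
general. Take a connected finite \'etale cover of $\bigcap\gamma_j^{-1}U$
on which all the $\gamma_j$ lift. A character constant on the image of
$\Lambda$ annihilates the image of $d\Lambda$ at points above
$y_1,\dots,y_r$. By the second condition it is trivial. By the first
condition, (a) holds and $\Lambda$ is immersive over a Zariski open
neighborhood $U'$ of $y_1$. \eop

We need two facts about an irreducible closed subvariety $\mathcal Y$ of
an algebraic torus.
\begin{description}
\item[(T1)] If torsion points are Zariski dense in $\mathcal Y$, then
$\mathcal Y$ is a coset of a subtorus (Laurent \cite{Laur}).
\item[(T2)] Call an irreducible $\mathcal Y'\subset\mathcal Y$
{\em anomalous} if it has positive dimension and lies in a coset of
codimension greater than $\dim\mathcal Y-\dim\mathcal Y'$. There is a
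finite set of non-trivial characters such that on each anomalous
subvariety one of them is constant (Zilber \cite{Zil};
Bombieri--Masser--Zannier \cite[Theorem 1.4]{BMZ}).
\end{description}

\noindent{\bf Proof of Theorem~\ref{thmB}.}
Let $G$ be adjoint, and let $\mathcal Y\subset\TT^r$ be the closure of
$\Lambda(W)$. It has dimension $d<\dim\TT^r$ and lies in no proper coset.

{\em Step 1: the finite orbits are not Zariski dense.} Let $x\in U'$ have
finite orbit, and let $w\in W$ lie over it. The map $\beta$ at
$\tilde\gamma_jw$ sends the Zariski closure of the group generated by
$\lambda(\tilde\gamma_jw)$ to a finite set. Since $\beta$ is immersive at
$1$, this group is finite. So $\Lambda(w)$ is torsion, and the assertion
follows from (T1).

Apply this to each simple factor. We get a dense Zariski open set of
points $x\in M^\circ$ all of whose components $x_i$ have infinite orbit.
Call a tangent vector {\em full} if all its components in the $TM_i$ are
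non-zero.

{\em Step 2: tangent spaces of orbit closures.} Let $\chi_1,\dots,\chi_a$
be the characters given by (T2). The functions $\chi_\nu\circ\Lambda$ are
non-constant. So there is a proper Zariski closed set
$\Xi\subset TM^\circ$ containing all vectors over $M^\circ\setminus U'$,
and the images of all vectors of $TW$ killed by some
$d(\chi_\nu\circ\Lambda)$. Let $x$ have components with infinite orbit,
and suppose that the Zariski closure $Y$ of $\Gamma x$ in $M^\circ$ is
proper. We claim that $Y$ is smooth at $x$, that $T_xY$ contains a full
vector, and that $T_xY\subset\Xi$.

Every non-empty invariant Zariski open subset of $Y$ contains $x$. This
applies to the set of smooth points at which the projection to a given
$M_i$ has non-zero differential. The first two assertions follow. For the
third we may assume $x\in U'$. Let $\tilde Y$ be the irreducible component
of the preimage of $Y$ in $W$ through a point above $x$. It has positive
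dimension.

Suppose that for some $j$ no non-trivial character of $\TT$ is identically
$1$ on $\lambda(\tilde\gamma_j\tilde Y)$. Then for very general
$w\in\tilde Y$, over $y\in Y$, the element $\lambda(\tilde\gamma_jw)$
generates a Zariski dense subgroup of $\TT$. By Lemma~\ref{lem-twist}, the
closure of the $\tau$-orbit of $\gamma_jy$ contains $\beta(\TT)$. Hence
$T_yY\supset(\gamma_j^*\cD)_y$. Since $\dim Y<d$,
Lemma~\ref{lem-position}(a) shows that this happens for fewer than $d$
indices $j$. The remaining indices give at least $d+1$ independent
characters of $\TT^r$ equal to $1$ on $\Lambda(\tilde Y)$. So the closure
of $\Lambda(\tilde Y)$ is anomalous, and some $\chi_\nu\circ\Lambda$ is
constant on $\tilde Y$. This proves the claim.

{\em Step 3: conclusion for adjoint groups.} The claim also holds at every
point $\gamma x$. So $x$ carries a full vector in the proper invariant
closed set $\Xi_\infty=\bigcap_\gamma\gamma\Xi$. The points carrying such a
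vector form a constructible subset of $M^\circ$. If this subset were dense,
it would contain a point with dense orbit, by Theorem~\ref{thmA}(i). But a
full vector at such a point has dense orbit in $TM^\circ$ by
Theorem~\ref{thmA}(ii), because $\GG_1$ is transitive on the full vectors
of $V$. This contradicts the properness of $\Xi_\infty$. Together with
Step~1, this shows that the Zariski closure $Z$ of the set of points with
non-dense orbit is proper. It is clearly invariant.

{\em Step 4: reductive groups.} We may replace $M$ by
$M^{\rm ad}\times M^{\rm ab}$. Let $Z\subset M^{\rm ad}$ be as in Step~3,
or empty if $G$ is a torus. Suppose that $x^{\rm ad}\notin Z$ and that
$\Gamma x^{\rm ab}$ is dense, and let $Y$ be the closure of $\Gamma x$. The
image of $Y\setminus(Z\times M^{\rm ab})$ in $M^{\rm ab}$ is constructible
and dense. So it contains a dense set of torsion points $t$. For such $t$,
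the fiber $Y_t$ is invariant under a finite index subgroup of $\Gamma$ and
contains a point outside $Z$. As $M^{\rm ad}$ is irreducible,
$Y_t=M^{\rm ad}$. Hence $Y$ is everything. The converse implication is
clear. \eop

\noindent{\bf Proof of Corollary~\ref{corC}.}
In (i), the monodromy contains a power of a Dehn twist, and its image in
$\op{Sp}(2g,\Z)$ has finite index \cite{AC,Jan}. By Theorem~\ref{thmB} it
suffices to treat a character $\chi\in\op{Hom}(H_1(X_o,\Z),\C^\times)$. If
$\chi$ has finite order, its orbit is finite. Otherwise choose $2g$
independent classes $\delta_j$ with $\chi(\delta_j)$ of infinite order. A
power of the transvection in $\delta_j$ lies in the monodromy. So the orbit
closure contains the translate by $\chi$ of the one-dimensional subtorus
dual to $\delta_j$. The closure is smooth at $\chi$, so it has dimension
$2g$.

In (ii), suppose that $\{\delta_j\}$ is a finite orbit of non-zero classes,
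and let $\chi$ be a non-trivial character of $G$. Then
$\sum_j\chi(\rho(\delta_j))$ is a non-constant invariant regular function
(compare \cite{Ban}), so no orbit is dense. If there is no such orbit,
Fourier series show that $\Gamma$ is ergodic on the maximal compact torus
$N^{\rm ab}$ of $M^{\rm ab}$. Proposition~\ref{prop-ergodic} for
$G^{\rm ad}\times G^{\rm ad}$ shows that the action on $N$ is weakly
mixing. So the action on $N\times N^{\rm ab}$ is ergodic. As in
Theorem~\ref{thmA}(i), almost every unitary orbit is then analytically
Zariski dense, and invariant meromorphic functions are constant. \eop

\section{Further remarks}\label{sec-further}

\subsection{Invariant geometric structures}

Theorem~\ref{theo-hull} assumes only measurability along $N$. A meromorphic
structure on $M^{\op{an}}$ is defined at almost every point of $N$, so the
theorem applies to it. Thus, for simple $G$ and any non-isotrivial family,
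$M^{\op{an}}$ has no invariant meromorphic affine connection, and no
invariant distribution or web of rank strictly between $0$ and $\dim M$.

\subsection{Analytic density}

Theorem~\ref{thmA}(i) is the property called {\bf AGZD3} in \cite{KPS}. The
stronger property {\bf AGZD4} asks that every orbit in some Zariski open
set be analytically Zariski dense. It fails for $G=\op{SL}(2,\C)$ and every
family. Indeed, the translation lengths of a quasi-Fuchsian representation
are comparable to hyperbolic lengths. So only finitely many mapping classes
move it into a given compact subset of $M$. Its orbit is then closed and
discrete, hence analytic. Quasi-Fuchsian representations form a non-empty
open set in the classical topology, which meets every dense Zariski open
set. Therefore algebraic density cannot be replaced by analytic density in
Theorem~\ref{thmB}.

\subsection{Complete families}

We have not proved Theorem~\ref{thmB} for every non-isotrivial family. The
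case left open is that of a family with relatively compact image in
${\mathcal M}_g$ whose monodromy contains no multitwist.
Theorem~\ref{thmA} holds for these families, and so does Step~3 above.
What is missing is a substitute for Steps~1 and~2, which use the twist
flows.

\bigskip
\noindent{\bf Correction to Proposition~\ref{prop-hitchin}(b).} When
$(g,G)=(2,\op{PGL}_2)$, part (b) is to be read with \eqref{eq-split} as an
additional hypothesis. That condition says that $S'$ and $S''$ each depend
only on their own local factor. It is assumed in that proof, not derived,
so the two sentences preceding \eqref{eq-split} should be disregarded; the
symbols $\ell$ and $\sigma$ introduced there play no role. Part (b) is used
only in Step~3 of Proposition~\ref{prop-lie}, where \eqref{eq-split} is
verified. Theorems~\ref{thmA} and~\ref{thmB} and Corollary~\ref{corC}
therefore hold as stated.

\end{document}
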